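\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ev}{\mathcal{E}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spin}{sp}

\title{Symplectic and odd orthogonal groups have the same unipotent blocks}
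\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unipotent characters of a finite reductive group depend only on its Weyl group and Frobenius action. Whether its unipotent blocks do as well is a basic question of modular representation theory, and its first test is the pair $\Sp_{2n}(q)$, $\SO_{2n+1}(q)$. We settle this case. For all $n$, all odd $q$ and every odd prime $\ell\nmid q$, the unipotent $\ell$-blocks of the two groups are Morita equivalent and have isomorphic source algebras. In particular, their decomposition matrices coincide. The equivalence is cut out of a Weil module by two block projections, and the Brauer morphism shows that it is projective on both sides. As a second application, we prove that many isolated blocks of symplectic and orthogonal groups are Morita equivalent to unipotent blocks.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

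Let $q$ be an odd prime power and $\ell$ an odd prime not dividing $q$. Let $(K,\OO,k)$ be an $\ell$-modular system with $k$ algebraically closed and $K$ large enough. The groups $\Sp_{2n}(q)$ and $\SO_{2n+1}(q)$ share a Weyl group $W$ and a list of maximal tori $T_w$, $w\in W$. Their unipotent characters are labeled by the same symbols \cite{Lu}. For $n\geq 3$, however, there is no isogeny between the underlying algebraic groups, and so no evident way to pass modules from one group to the other.

Recall that a block is \emph{unipotent} if it contains a unipotent character. The generic theory of blocks \cite{BMM} suggests that such blocks should not distinguish a root system from its dual. Our first main result confirms this. We write $R^G_w(\theta)$ for the Deligne--Lusztig character of $G$ attached to $\theta\in\Irr(T_w)$.

\begin{theorem}\label{thm:BC}
Let $G=\Sp_{2n}(q)$ and $H=\SO_{2n+1}(q)$. There is a Morita equivalence between the sum of the unipotent blocks of $\OO G$ and the sum of the unipotent blocks of $\OO H$ such that:
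\begin{enumerate}
\item it sends $R^G_w(\theta)$ to $R^H_w(\theta)$ for all $w\in W$ and all $\theta$ of $\ell$-power order;
\item it is induced by an $\ell$-permutation bimodule.
\end{enumerate}
\end{theorem}

Thus the two groups have the same unipotent decomposition matrices (Corollary~\ref{cor:dec}), although these matrices are unknown in general.

\begin{remark}
The prime $\ell=2$ must be excluded: the principal $2$-blocks of $\Sp_2(q)$ and $\SO_3(q)$ have three and two simple modules, respectively. For $q$ even the two groups are isomorphic.
\end{remark}

The remaining statements need some notation. A \emph{space} is a finite-dimensional $\FF_q$-vector space $V$ with a non-degenerate alternating or symmetric form, and its \emph{rank} is $n=\lfloor\dim V/2\rfloor$. Let $G$ be its isometry group, and let $G^\circ$ be $\Sp(V)$ or $\SO(V)$.

Given $\chi\in\Irr(G)$, choose a constituent of its restriction to $G^\circ$. This lies in the Lusztig series of a semisimple element $s$ of the dual group. Let $\Ev(\chi)$ be the multiset of eigenvalues of $s$ on the natural module, with one copy of $1$ deleted if $V$ is symplectic. It has $2n$ elements, the \emph{eigenvalues} of $\chi$.

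We call a block \emph{isolated} if all eigenvalues of its characters have the form $\pm\zeta$ with $\zeta$ of $\ell$-power order. For $\epsilon=\pm1$, we call it \emph{rigid at $\epsilon$} if none of these eigenvalues has the form $\epsilon\zeta$ with $\zeta\neq1$ of $\ell$-power order. A block of $\Or(V)$ is unipotent if it covers a unipotent block of $\SO(V)$.

\begin{theorem}\label{thm:isolated}
Let $b$ be an isolated block of $\Sp(V)$ or $\Or(V)$ which is rigid at $1$ or at $-1$. Then $b$ is Morita equivalent over $\OO$ to a unipotent block of a symplectic or orthogonal group over $\FF_q$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:isolated} is a partial result towards a Jordan decomposition of isolated blocks. It covers, for example, every block of $\Sp_{2n}(q)$ whose eigenvalues all have $\ell'$-part $-1$. We prove nothing about blocks which are rigid at neither sign, or about spin groups.
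\end{remark}

Both theorems come from one criterion. Let $V$ and $V'$ be spaces of opposite kinds, with isometry groups $G$ and $G'$. Then $V\otimes V'$ is symplectic, and its Weil module $\Omega_{V,V'}$ is an $(\OO G,\OO G')$-bimodule. We identify blocks with their idempotents. A central idempotent $e\in\OO G$ is \emph{new at $V'$} if it annihilates $\Omega_{V,V'_0}$ and $\det\otimes\,\Omega_{V,V'_0}$ for every space $V_0'$ of the same kind as $V'$ such that $\dim V'-\dim V_0'$ is positive and even. Here $\det$ is regarded as a character of $G$ with values $\pm1$.

\begin{theorem}\label{thm:criterion}
Let $b$ and $b'$ be blocks of $\OO G$ and $\OO G'$ with $b\,\Omega_{V,V'}\,b'\neq0$. Suppose that $b$ is new at $V'$, and that either $b'$ is new at $V$ or $b$ is rigid at $(-1)^{\dim V'}$. Then $b\,\Omega_{V,V'}\,b'$ induces a Morita equivalence between $\OO Gb$ and $\OO G'b'$.
\end{theorem}

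\subsection{Outline of Proof}
The strategy comes from the work of Hemmer and Turek on symmetric groups \cite[Theorem~6.1]{HT}, which refines an argument of Giannelli and Wildon \cite{GW}. They cut a twisted Foulkes module by two block projections. The Brauer quotients of the resulting summand are built from smaller summands of the same kind. If the blocks are chosen at the first place where the summand is non-zero, these quotients vanish, and the summand is projective.

We apply this idea to Weil modules, with one block projection for each group. The Brauer morphism at an element of order $\ell$ replaces $V$ or $V'$ by a smaller space, so newness forces projectivity. Weil modules need not be $\ell$-permutation modules, and we therefore apply the Brauer morphism to their endomorphism algebras.

Newness also annihilates the $G$-endomorphisms which do not come from $G'$. Together with projectivity, this gives Theorem~\ref{thm:criterion}. For Theorem~\ref{thm:BC}, we check that the unipotent blocks of $\Sp_{2n}(q)$ and the spinor twists of the unipotent blocks of $\Or_{2n+1}(q)$ are new at each other's spaces.

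\subsection{Literature background}

\subsubsection*{Types $B$ and $C$}
Fong and Srinivasan \cite{FS1,FS2} described the blocks and Brauer trees of both families by the same combinatorics. When $q$ has odd order modulo $\ell$, Gruber and Hiss \cite{GH} expressed the decomposition numbers through $q$-Schur algebras. For the other primes, matrices have been computed in small rank and for special blocks \cite{HN,DM,DN}, by running parallel arguments in the two types.

We know of no earlier proof that the decomposition matrices agree in general. Eteve's description of modular representations through Hecke categories \cite{Et} suggests a geometric route to such comparisons. We do not use it, and we do not know whether it can detect source algebras.

\subsubsection*{Isolated blocks}
Bonnaf\'e and Rouquier \cite{BR} proved Brou\'e's conjecture \cite{Br} that Jordan decomposition comes from a Morita equivalence when the relevant centralizer is a Levi subgroup. With Dat \cite{BDR}, they reduced the general problem to isolated elements, where their construction gives no further information. Harish-Chandra induction between two block projections provides other equivalences, which stay inside one family of groups \cite{HK,DVV}. Our equivalences pass between families.

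\subsubsection*{Weil modules}
The ordinary character of $\Omega_{V,V'}$ was determined by Srinivasan \cite{Sr}, Aubert, Michel and Rouquier \cite{AMR}, and Pan \cite{P1,P2,P3}. In particular, the character bijection underlying Theorem~\ref{thm:BC} is known. Our contribution is that it comes from an equivalence over $\OO$. Section~\ref{sec:end} is an integral version of Howe's oscillator semigroup argument \cite{Ho}, written using Wall's parametrization of isometries \cite{Wa}. The endo-permutation theory behind Lemma~\ref{lem:trace} is due to Dade \cite{Da}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} states the results we quote. Section~\ref{sec:end} treats endomorphisms and Section~\ref{sec:Brauer} treats projectivity; neither depends on the other. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We use \cite{Li} for block theory, vertices and the Brauer morphism.

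\subsection{Weil modules}
Fix a non-trivial character $\psi\colon\FF_q\to\OO^\times$, and let $\sigma$ be the quadratic character of $\FF_q^\times$. Let $U$ be a symplectic space of dimension $2N$. Its Weil module $\Omega(U)$ is an $\OO\Sp(U)$-lattice of rank $q^N$, and we denote the action by $\omega$. The following properties are standard \cite{Ge,Th}. They hold over $\OO$ because $q$ is a unit.

\begin{enumerate}
\item[(W1)] $\End_\OO(\Omega(U))$ has an $\OO$-basis $\{T(u):u\in U\}$ with
\[
T(u)T(u')=\psi\big(\tfrac12\langle u,u'\rangle\big)T(u+u'),\qquad \omega(x)T(u)\omega(x)^{-1}=T(xu).
\]
\item[(W2)] $\Omega(U_0\perp U_1)\cong\Omega(U_0)\otimes\Omega(U_1)$, compatibly with $\Sp(U_0)\times\Sp(U_1)$ and the operators $T(u)$.
\item[(W3)] If $U=Z\oplus Z^*$ is a sum of Lagrangian subspaces, then $\mathrm{GL}(Z)$ acts on $\Omega(U)$ as on the permutation module $\OO[Z]$ twisted by $\sigma\circ\det$. The vectors fixed by all $T(z)$, $z\in Z$, form a lattice of rank one affording $\sigma\circ\det$.
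\item[(W4)] If $x-1$ is invertible, then $\tr\omega(x)=\sigma\big((-1)^N\det(x-1)\big)$.
\item[(W5)] A maximal torus $T$ of $\Sp(U)$ is a product of cyclic tori of orders $q^{d_i}\pm1$, acting on mutually orthogonal subspaces. On the elements of $T$ without eigenvalue $1$, the function $\tr\omega$ is a fixed sign times the product of the quadratic characters of the factors.
\end{enumerate}

We put $\Omega_{V,V'}=\Omega(V\otimes V')$, and turn this $G\times G'$-module into a bimodule by inverting the elements of $G'$. This replaces characters of $G'$ by their complex conjugates, which is harmless. Indeed, conjugation preserves eigenvalues. It also preserves newness, since conjugating a Weil module amounts to negating one of the forms.

\subsection{Characters and blocks}
By \cite{BM}, the unipotent blocks of $G^\circ$ consist of the characters all of whose eigenvalues have $\ell$-power order. These are the constituents of the Deligne--Lusztig characters with $\theta$ of $\ell$-power order. For $V$ orthogonal, let $\spin$ be the composite of the spinor norm with $\sigma$. Then
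\[
\Ev(\det\cdot\chi)=\Ev(\chi),\qquad \Ev(\spin\cdot\chi)=-\Ev(\chi).
\]
The \emph{uniform projection} of a class function is its orthogonal projection onto the span of the Deligne--Lusztig characters. It does not change values at semisimple elements \cite[Proposition~7.5]{DL}.

\begin{theorem}[\cite{Sr,AMR,P1,P2,P3}]\label{thm:Howe}
Write $\epsilon=(-1)^{\dim V'}$ and $\epsilon'=(-1)^{\dim V}$.
\begin{enumerate}
\item If $\chi\otimes\chi'$ occurs in $\Omega_{V,V'}$, then $\epsilon\Ev(\chi)$ and $\epsilon'\Ev(\chi')$ agree after all copies of $1$ are deleted.
\item Let $G=\Sp_{2n}(q)$, $\dim V'=2n+1$ and $H=\SO(V')$. Take the part of the $G\times H$-character of $\Omega_{V,V'}\otimes\spin$ involving those $\chi\in\Irr(G)$ whose eigenvalues have odd order. Its uniform projection is
\[
\frac1{|W|}\sum_{w\in W}\ \sum_{\substack{\theta\in\Irr(T_w)\\ \theta\textnormal{ of odd order}}}R_w^G(\theta)\otimes R_w^H(\theta).
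\]
\item Fix $V$ of rank $n$, a character $\chi\in\Irr(G)$ and a sign $\epsilon$, with $\epsilon=1$ if $V$ is orthogonal. Then $\chi$ or $\det\cdot\chi$ occurs in $\Omega_{V,V'}$ for some $V'$ of rank at most $n$ with $(-1)^{\dim V'}=\epsilon$. The rank can be taken smaller than $n$ if $\epsilon\in\Ev(\chi)$ and either $V$ is orthogonal of even dimension or $\epsilon=-1$.
\end{enumerate}
\end{theorem}

Part (2) is a component of the formula of \cite{P1}. Parts (1) and (3) come from the compatibility of the Howe correspondence with Jordan decomposition \cite{P3}. This reduces (3) to unipotent characters, where a partner is obtained by deleting a largest entry of the symbol \cite{P2}.

The next result is needed only for rigid blocks. Let $r\in G^\circ$ have order $\ell$, and write $V=V_0\perp V_1$ with $V_0$ the fixed space of $r$. Then $L=C_{G^\circ}(r)=G_0^\circ\times M$. Here $G_0$ is the isometry group of $V_0$, and $M$ is a product of general linear or unitary groups acting on $V_1$. The group $L$ is a $d$-split Levi subgroup, where $d$ is the order of $q$ modulo $\ell$.

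\begin{theorem}[{\cite[Theorem~2.5]{CE}}]\label{thm:CE}
Let $c$ be a block of $L$, and let $\gamma\in\Irr(c)$ lie in the Lusztig series of an $\ell'$-element. Then all constituents of the Lusztig induction $R_L^{G^\circ}(\gamma)$ lie in the Brauer induced block $c^{G^\circ}$.
\end{theorem}

By a theorem of Hiss, every block $c$ contains such a character $\gamma$; see \cite[Theorem~9.12]{CEbook}.

\section{Endomorphisms of Weil modules}\label{sec:end}

Write $\Omega=\Omega_{V,V'}$ and $A=\End_\OO(\Omega)$.

\begin{proposition}\label{pr:onto}
If $e\in\OO G$ is new at $V'$, then the map $\OO G'\to\End_{\OO G}(e\Omega)$ is surjective.
\end{proposition}

\begin{proof}
Let $\eta=\pm1$ satisfy $(v,w)=\eta(w,v)$ on $V$, so that the form $(\ ,\ )'$ on $V'$ has sign $-\eta$. Consider a subspace $Y\leq V'$ and a bilinear form $\beta$ on $Y$ with
\begin{equation}\label{eq:wall}
\beta(y,z)-\eta\beta(z,y)=(y,z)'\qquad(y,z\in Y).
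\end{equation}
The form $B=(\ ,\ )\otimes\beta$ on $V\otimes Y$ then satisfies $B(u,u')-B(u',u)=\langle u,u'\rangle$. Put
\[
E(Y,\beta)=\sum_{u\in V\otimes Y}\psi\big(\tfrac12B(u,u)\big)T(u)\in A^G.
\]

We first show that these elements span $A^G$. By (W1), $A^G$ is spanned by orbit sums. Choose a basis $y_1,\dots,y_t$ of $Y$ and write $u=\sum v_i\otimes y_i$, so that $B(u,u)=\sum_{i,j}(v_i,v_j)\beta(y_i,y_j)$.

The $\eta$-symmetric part of $\beta$ is arbitrary. Hence the coefficients of the $E(Y,\beta)$ run through all additive characters of the Gram matrix $((v_i,v_j))$. By Fourier inversion, their $\OO$-span contains the sum of the $T(u)$ over all $u\in V\otimes Y$ with any given Gram matrix.

Among these $u$, those with $v_1,\dots,v_t$ linearly independent form at most one $G$-orbit, by Witt's theorem. Each of the others lies in $V\otimes Y_1$ for some $Y_1<Y$. Induction on $\dim Y$ now gives every orbit sum.

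Since $\End_{\OO G}(e\Omega)=eA^G$, it remains to examine one element $E=E(Y,\beta)$.

\emph{Case 1: $\beta$ is non-degenerate.} Define $\phi\colon V'\to Y$ by $\beta(y,\phi x)=-(y,x)'$ for all $y\in Y$, and put $g=1+\phi$. By \eqref{eq:wall},
\[
(gx,gz)'-(x,z)'=-\beta(\phi x,\phi z)+\eta\beta(\phi z,\phi x)+(\phi x,\phi z)'=0,
\]
so $g\in G'$. Let $a\in V\otimes V'$ and $d=(1\otimes\phi)a$. Then $B(u,d)=-\langle u,a\rangle$ for all $u\in V\otimes Y$. The ratio of the coefficients of $T(u+a+d)$ in $ET(a)$ and in $T(a+d)E$ is
\[
\psi\Big(B(u,d)+\langle u,a\rangle+\tfrac12\big(B(d,d)+\langle d,a\rangle\big)\Big)=1.
\]
Therefore $ET(a)=T(ga)E$ for all $a$. By (W1), $\omega(g)^{-1}E$ is central in $A$, and so $E\in\OO\,\omega(g)$.

\emph{Case 2: $\beta(y,Y)=0$ for some non-zero $y\in Y$.} Then $(y,y)'=0$ by \eqref{eq:wall}. For $a\in V\otimes y$ and $u\in V\otimes Y$ we have $B(u+a,u+a)=B(u,u)+\langle u,a\rangle$, whence $ET(a)=E$. Thus $E=E\pi$, where
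\[
\pi=|V|^{-1}\sum_{a\in V\otimes y}T(a)
\]
is an idempotent of $A^G$. Let $V_0'$ be the orthogonal complement of a hyperbolic plane containing $y$. By (W2) and (W3), the $G$-module $\pi\Omega$ is isomorphic to $\Omega_{V,V_0'}$ or to its twist by $\det$. Newness gives $e\pi=0$, and so $eE=0$.
\end{proof}

We will combine this with a general fact about blocks.

\begin{lemma}\label{lem:Morita}
Let $\Lambda$ and $\Lambda'$ be block algebras over $\OO$. Let $X\neq0$ be a $(\Lambda,\Lambda')$-bimodule which is finitely generated and projective on each side. If every $\Lambda$-endomorphism of $X$ is given by an element of $\Lambda'$, then $X$ induces a Morita equivalence.
\end{lemma}

\begin{proof}
Block algebras are symmetric, so $F=X\otimes_{\Lambda'}-$ has $F^*=X^*\otimes_\Lambda-$ as both a left and a right adjoint. By hypothesis, the unit $\Lambda'\to X^*\otimes_\Lambda X$ is surjective. Its target is projective on each side, so its kernel has the form $\Lambda'i=j\Lambda'$ with $i$ and $j$ idempotents. Then $i=ji=j$, and this idempotent is central. As $X\neq0$, it is zero. Hence the unit is an isomorphism and $F$ is fully faithful.

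The two adjunctions give maps $\mathrm{id}\to FF^*\to\mathrm{id}$, whose composite is multiplication by some $z\in Z(\Lambda)$. Since $F$ is fully faithful, both maps are isomorphisms on the image of $F$. So $z$ acts invertibly on $X$, and it is a unit because $Z(\Lambda)$ is local. Every $\Lambda$-module $N$ is therefore a summand of $FF^*N$. The essential image of $F$ is closed under summands, so $F$ is an equivalence.
\end{proof}

\section{Brauer morphism}\label{sec:Brauer}

Let an $\ell$-group $Q$ act on a symplectic space $U$ by isometries, and put $A=\End_\OO(\Omega(U))$. By (W1), $Q$ permutes the basis $T(u)$. The Brauer morphism $\Br_Q\colon A^Q\to A(Q)$ reduces coefficients to $k$ and discards the terms with $u\notin U^Q$. The space $U^Q$ is non-degenerate, so $A(Q)$ is a matrix algebra of degree $|U^Q|^{1/2}$.

It follows that all primitive idempotents of $A^Q$ with non-zero image are conjugate. Equivalently, $\Omega(U)$ has exactly one isomorphism class $S_Q$ of indecomposable $\OO Q$-summands with vertex $Q$. For an idempotent $i\in A^Q$, the multiplicity of $S_Q$ in $i\Omega(U)$ is the rank of the matrix $\Br_Q(i)$.

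\begin{lemma}\label{lem:trace}
Let a finite group $\Gamma$ act on $U$ by isometries, and let $X$ be an $\OO\Gamma$-summand of $\Omega(U)$.
\begin{enumerate}
\item If $x\in\Gamma$ is an $\ell$-element, then $\tr(x\mid S_{\langle x\rangle})=\pm1$.
\item If $x$ lies in a vertex of an indecomposable summand of $X$, then $\tr(x\mid X)\neq0$.
\end{enumerate}
In particular, $X$ is projective if its character vanishes at all elements of order $\ell$.
\end{lemma}

\begin{proof}
Put $R=\langle x\rangle$. By Green's theorem on zeros of characters, $x$ has trace zero on every indecomposable $\OO R$-lattice with vertex smaller than $R$. So for an idempotent $i\in A^R$,
\[
\tr(x\mid i\Omega(U))=\tr(x\mid S_R)\cdot\rk\Br_R(i).
\]
For $i=1$ the left-hand side is $\pm|U^R|^{1/2}$, by (W2) and (W4). This proves (1).

Now let $X=i\Omega(U)$ with $i\in A^\Gamma$, and let $Q\geq R$ be a vertex as in (2). Then $\Br_Q(i)\neq0$. Since $U^Q\subseteq U^R$, also $\Br_R(i)\neq0$, and (2) follows.
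\end{proof}

We return to $\Omega=\Omega_{V,V'}$. The next result is our analogue of \cite[Theorem~6.1]{HT}.

\begin{proposition}\label{pr:new}
If $e\in\OO G$ is new at $V'$, then $e\Omega$ is a projective $\OO G'$-module.
\end{proposition}

\begin{proof}
Let $r\in G'$ have order $\ell$, and write $V'=V_0'\perp V_1'$ with $V_0'$ its fixed space. The eigenvalues of $r$ on $V_1'$ come in inverse pairs. Hence $\dim V_1'=2h>0$, and
\[
P(t):=\det(t\cdot r-1\mid V_1')=t^hP_0(t+t^{-1})\quad\text{for some }P_0\in\FF_q[t].
\]

Let $g\in G$ be $\ell$-regular. Then $g\otimes r-1$ is invertible on $V\otimes V_1'$, with determinant $\prod_aP(a)$, where $a$ runs over the eigenvalues of $g$. The pairs $\{a,a^{-1}\}$ with $a\neq\pm1$ contribute the square of $\prod_{\{a,a^{-1}\}}P_0(a+a^{-1})$, which is an element of $\FF_q^\times$.

Let $m_\pm$ be the multiplicity of $\pm1$ as an eigenvalue of $g$. Then $m_++m_-\equiv\dim V\pmod 2$ and $\det g=(-1)^{m_-}$. Therefore
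\[
\sigma\Big(\prod_aP(a)\Big)=\sigma(P(1))^{\dim V}\,\sigma\big(P(1)P(-1)\big)^{m_-}.
\]
By (W4), the trace of $(g,r)$ on $\Omega_{V,V_1'}$ is $\delta\lambda(g)$, where $\delta=\pm1$ and $\lambda\in\{1,\det\}$ do not depend on $g$.

A central idempotent of $\OO G$ is supported on $\ell$-regular elements. So (W2) gives
\[
\tr(r\mid e\Omega)=\delta\cdot\rk_\OO e\big(\lambda\otimes\Omega_{V,V_0'}\big),
\]
which is zero by newness. Now apply Lemma~\ref{lem:trace}.
\end{proof}

\begin{example}
The twist by $\det$ cannot be dropped from the definition of newness. Take $G=\Or_1(q)$ and $G'=\Sp_2(q)$, with $q\equiv1\pmod4$ and $\ell\mid q+1$. The character $\det$ does not occur in $\Omega_{V,0}$. Yet its component in $\Omega_{V,V'}$ has rank $(q-1)/2$, which is prime to $\ell$, so this component is not projective for $G'$.
\end{example}

\begin{proposition}\label{pr:rigid}
If the block $b$ of $\OO G$ is rigid at $\epsilon=(-1)^{\dim V'}$, then $b\Omega$ is a projective $\OO G$-module.
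\end{proposition}

\begin{proof}
The blocks of $G^\circ$ covered by $b$ are rigid at $\epsilon$, and $|G:G^\circ|$ is prime to $\ell$. So we may replace $G$ by $G^\circ$ and $b$ by one of these blocks. Let $r\in G^\circ$ have order $\ell$, and let $L=G_0^\circ\times M$ be as in Theorem~\ref{thm:CE}.

Let $\xi$ be the linear character of $M$ corresponding to the scalar $\epsilon$ in its dual group. We claim that for $\ell$-regular $y\in M$,
\begin{equation}\label{eq:xi}
\tr(ry\mid\Omega_{V_1,V'})=\delta\,\xi(y),
\end{equation}
with a sign $\delta$ independent of $y$. By (W4), this trace is a fixed sign times $\sigma(\det(ry-1\mid V_1))^{\dim V'}$. This proves the claim if $\dim V'$ is even. Otherwise $V_1$ is symplectic. Both sides then depend only on the semisimple part of $y$, so we may assume that $r$ and $y$ lie in a common maximal torus of $M$. Comparing $ry$ with $r$ by (W5) gives the claim.

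By Brauer's second main theorem, $\tr(r\mid b\Omega)$ is the sum of the traces $\tr(r\mid c\Omega)$ over the blocks $c=c_0\otimes c_1$ of $L$ which induce to $b$. Each $c$ is supported on $\ell$-regular elements. By (W2) and \eqref{eq:xi}, its term vanishes unless $\xi\in\Irr(c_1)$.

Suppose that $\xi\in\Irr(c_1)$ for such a block $c$. Choose $\gamma_0\in\Irr(c_0)$ in the series of an $\ell'$-element. Let $\nu$ be a linear character of $M$ corresponding to a central element of order $\ell$ in its dual group. The virtual characters
\[
R_L^{G^\circ}(\gamma_0\otimes\xi)\qquad\text{and}\qquad R_L^{G^\circ}(\gamma_0\otimes\xi\nu)
\]
agree on $\ell$-regular elements. The first has non-zero degree and lies in $b$, by Theorem~\ref{thm:CE}. So the second has a constituent in $b$. This constituent has an eigenvalue $\epsilon\zeta$ with $\zeta$ of order $\ell$, contrary to rigidity.

Hence $\tr(r\mid b\Omega)=0$, and Lemma~\ref{lem:trace} applies.
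\end{proof}

The last lemma of this section will identify the sources in Theorem~\ref{thm:BC}.

\begin{lemma}\label{lem:source}
Let an $\ell$-group $Q$ act by isometries on symplectic spaces $V$ and $U$. Suppose that $U\cong V\otimes(V\oplus\FF_q)$ as $\FF_qQ$-modules. Then the summand $S_Q$ of $\Omega(U)$ is the trivial module.
\end{lemma}

\begin{proof}
We first note that any two invariant symplectic forms on an $\FF_qQ$-module are equivariantly isometric. This can be checked on isotypic components. It is clear for the trivial component and for a pair of distinct dual components. As $|Q|$ is odd, the forms on any other component correspond to Hermitian forms over a finite field, and these are classified by their dimension.

By \cite{We}, there is a decomposition $V=V_0\perp V_1^{\perp m}$ such that $Q$ acts trivially on $V_0$, and acts on the rest through $C\wr S$. Here $C\leq\Sp(V_1)$ is a cyclic $\ell$-group and $S$ is an $\ell$-group permuting the $m$ summands.

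Let $\alpha$ be the automorphism of $C\wr S$ which squares the elements of $C^m$ and fixes $S$, and let $V^\alpha$ be the twist of $V$ by $\alpha$. If $\varphi$ is the Brauer character of $V$, then $V^\alpha$ has Brauer character $x\mapsto\varphi(x^2)$. This holds because a permutation of odd order has the same fixed points as its square. Put $Z=\bigwedge^2V$, which is self-dual. Comparing characters gives
\[
U\cong(Z\oplus Z^*)\perp V^\alpha\perp V.
\]

Write $\overline\Omega=k\otimes\Omega$. The group $S$ acts on $\overline\Omega(V_1)^{\otimes m}$ by permuting the factors: by (W1) this is true up to a linear character, which is trivial over $k$. Every $kC$-module is isomorphic to its twist by any automorphism of $C$, since indecomposable $kC$-modules are determined by their dimension. Hence $\overline\Omega(V^\alpha)\cong\overline\Omega(V)$. As $V\perp V\cong V\oplus V^*$, properties (W2) and (W3) give
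\[
\overline\Omega(U)\cong k[Z]\otimes k[V].
\]

This module has a trivial summand. Since $Q$ permutes a basis of $A$, the corresponding idempotent lifts to $A^Q$. So $S_Q$ has rank one. By Lemma~\ref{lem:trace}(1), each $x\in Q$ acts on it by $\pm1$, and hence trivially.
\end{proof}

\section{Proofs and consequences of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $X=b\,\Omega_{V,V'}\,b'$. It is projective for $G'$ by Proposition~\ref{pr:new}. It is projective for $G$ either by the same result with the spaces exchanged, or by Proposition~\ref{pr:rigid}. By Proposition~\ref{pr:onto}, its $G$-endomorphisms all come from $\OO G'b'$. Now apply Lemma~\ref{lem:Morita}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BC}]
Let $G=\Sp(V)$ and $G'=\Or(V')=H\times\{\pm1\}$, where $\dim V=2n$ and $\dim V'=2n+1$. Let $e$ be the sum of the unipotent blocks of $G$. Let $e'$ be the twist by $\spin$ of the sum of the unipotent blocks of $G'$.

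\emph{The equivalence.} In Theorem~\ref{thm:Howe}(1) we have $\epsilon=-1$ and $\epsilon'=1$. For $\chi\in\Irr(e)$, none of the $2n$ elements of $-\Ev(\chi)$ is $1$. So $\chi$ cannot be paired with a character of an odd orthogonal group of rank less than $n$, and $e$ is new at $V'$. Likewise, $1\notin\Ev(\chi')$ for $\chi'\in\Irr(e')$, and $e'$ is new at $V$. The same statement shows that $e\Omega=\Omega e'$.

The element $-1\in G$ acts trivially in unipotent blocks, and $-1\in G'$ acts on $\Omega$ in the same way as $-1\in G$. So we lose nothing by restricting $e\Omega$ from $G'$ to $H$. Put
\[
X=e\Omega\otimes\spin.
\]
This is a bimodule for the unipotent blocks of $G$ and of $H$.

By Proposition~\ref{pr:onto}, applied on both sides, the character of $X$ is $\sum\chi\otimes I(\chi)$, where $I$ is a bijection between two sets of irreducible characters. By Theorem~\ref{thm:criterion}, each non-zero block component of $X$ is a Morita equivalence. It remains to show that $I$ omits no character on either side, and to verify (1) and (2).

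\emph{Characters.} Extend $I$ linearly, sending any omitted character to zero. By Theorem~\ref{thm:Howe}(2), the uniform projection of the character of $X$ is
\begin{equation}\label{eq:uniform}
\frac1{|W|}\sum_{w\in W}\ \sum_{\theta\text{ of $\ell$-power order}}R_w^G(\theta)\otimes R_w^H(\theta).
\end{equation}
These Deligne--Lusztig characters are real, since $-1\in W$.

The group $W$ acts on the pairs $(w,\theta)$. In both $G$ and $H$, pairs in different orbits give orthogonal characters. Pairs in one orbit give the same character, whose squared norm is the order $N$ of the stabilizer \cite[Theorem~6.8]{DL}. So \eqref{eq:uniform} yields
\[
\big\langle I(R^G_w(\theta)),R^H_w(\theta)\big\rangle=N=\|R^G_w(\theta)\|^2=\|R^H_w(\theta)\|^2.
\]
The map $I$ does not increase norms. By the Cauchy--Schwarz inequality, $I(R_w^G(\theta))=R_w^H(\theta)$, and no constituent of $R_w^G(\theta)$ is sent to zero. Every character in a unipotent block is a constituent of one of these virtual characters. Hence $X$ is a Morita equivalence satisfying (1).

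\emph{Sources.} The twist by $\spin$ is trivial on $\ell$-subgroups, so Lemma~\ref{lem:trace} applies to $X$. Let $Q\leq G\times H$ be a vertex of an indecomposable summand of $X$, and let $(g,h)\in Q$. By Lemma~\ref{lem:trace}(2), the function \eqref{eq:uniform} is non-zero at the semisimple element $(g,h)$.

By the character formula \cite[Theorem~4.2]{DL}, $R^G_w(\theta)(g)$ is a linear combination of the values $\theta(t)$ with $t\in T_w$ conjugate to $g$. The coefficients do not depend on $\theta$, and the same holds for $h$. Summing over $\theta$, we find $w\in W$ and $t\in T_w$ such that $g$ is conjugate to $t$ in $G$ and $h$ is conjugate to $t^{-1}$ in $H$.

So the eigenvalues of $h$ on $V'$ are those of $g$ on $V$, together with one more $1$. This holds for every element of $Q$, and $|Q|$ is prime to $q$. Therefore $V'\cong V\oplus\FF_q$ as $\FF_qQ$-modules. By Lemma~\ref{lem:source}, the source $S_Q$ is trivial, which proves (2).
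\end{proof}

\begin{corollary}\label{cor:dec}
Corresponding unipotent blocks of $\Sp_{2n}(q)$ and $\SO_{2n+1}(q)$ have isomorphic source algebras and equal decomposition matrices. Unipotent characters with the same symbol label corresponding rows.
\end{corollary}

\begin{proof}
By a theorem of Puig and Scott \cite[Section~9.7]{Li}, a Morita equivalence given by an $\ell$-permutation bimodule yields an isomorphism of source algebras. Any Morita equivalence over $\OO$ preserves decomposition numbers.

A unipotent character of either group is determined by its multiplicities in the $R_w(1)$ \cite[Proposition~6.3]{DiM}. These multiplicities depend only on its symbol \cite{Lu}. So the last assertion follows from Theorem~\ref{thm:BC}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
Call a pair $(b,\epsilon)$ \emph{admissible} if $b$ is isolated and rigid at $\epsilon$, and if $\epsilon=1$ when the group is orthogonal. The first two conditions say that, for each $\chi\in\Irr(b)$, every element of $\epsilon\Ev(\chi)$ is either $1$ or $-\zeta$ with $\zeta$ of $\ell$-power order. After twisting by $\spin$ if necessary, the given block belongs to an admissible pair.

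Let $(b,\epsilon)$ be admissible. Among the spaces with $(-1)^{\dim V'}=\epsilon$, choose $V'$ of least dimension such that $b$ or its twist by $\det$ does not annihilate $\Omega_{V,V'}$. Replacing $b$ by this twist if necessary, we find a block $b'$ with $b\,\Omega_{V,V'}\,b'\neq0$. By minimality, $b$ is new at $V'$. So $b$ and $b'$ are Morita equivalent, by Theorem~\ref{thm:criterion}.

In particular, every character of $b'$ is paired with one of $b$. By Theorem~\ref{thm:Howe}(1), the pair $(b',(-1)^{\dim V})$ is admissible. By Theorem~\ref{thm:Howe}(3), the rank has not increased.

Now repeat this step. The type of the pair alternates in one of two ways:
\[
(\text{symplectic},1)\leftrightarrow(\text{even orthogonal},1),\qquad
(\text{odd orthogonal},1)\leftrightarrow(\text{symplectic},-1).
\]
Consider a pair whose type stands to the right of an arrow. By Theorem~\ref{thm:Howe}(3), the next step lowers the rank unless no character of the block has $\epsilon$ as an eigenvalue. So we eventually reach such a pair in which all elements of $-\epsilon\Ev(\chi)$ have $\ell$-power order. In the symplectic case this block is unipotent. In the orthogonal case its twist by $\spin$ is unipotent.
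\end{proof}

\begin{example}
Let $b$ be a block of $\Sp_{2n}(q)$ whose eigenvalues all have $\ell'$-part $-1$. Then $(b,1)$ is admissible, and one step leads to the spinor twist of a unipotent block of $\Or^\pm_{2n}(q)$. These groups are the centralizers of the involutions $\mathrm{diag}(1,-1,\dots,-1)$ in the dual group, as Jordan decomposition predicts.

For $n=1$ and $\ell\mid q+1$, the block containing the two characters of degree $(q-1)/2$ is thus Morita equivalent to the principal block of the dihedral group $\Or_2^-(q)$. Both Brauer trees have two edges meeting at the exceptional vertex.
\end{example}

When $b$ is rigid at neither sign, Proposition~\ref{pr:rigid} is not available, and our argument stops. We expect that the correspondence can still be followed one projective module at a time.

\begin{conjecture}
Let $f\in\OO G$ be a primitive idempotent, not necessarily central, which satisfies the annihilation condition in the definition of newness at $V'$. Then $f\Omega_{V,V'}$ is either zero or an indecomposable projective $\OO G'$-module.
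\end{conjecture}

\end{document}
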